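\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Inc}{\mathcal{I}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\side}{side}

\title{On the exceptional points in Marstrand's slicing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marstrand's slicing theorem says that a typical line through a typical point of an $s$-dimensional planar set, $s>1$, meets the set in dimension $s-1$. Mattila asked how much of the set can lie on lines of a typical direction whose intersections with it are too small. We give the sharp answer. In almost every direction, the lines meeting a compact planar set in dimension at most $u$ cover a part of it of Hausdorff dimension at most $\max\{\frac32,1+u\}$. More generally, for lines ($k=1$) and planes ($k=2$) in $\R^d$, the sharp bound is $\max\{d-\frac k2,d-k+u\}$. The same bound holds for half-lines, which strengthens the recent sharp almost sure bounds for visible parts. The proof is a tube-counting argument in which overlaps are controlled by a two-scale covering estimate.
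\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Dimensions of slices}

Let $G(d,k)$ be the set of $k$-dimensional subspaces of $\R^d$, with its invariant probability measure $\gamma_{d,k}$. Suppose that $K\subset\R^d$ is compact and that $0<\Hm^s(K)<\infty$ for some $s>d-k$. The slicing theorem of Marstrand \cite{Mar54} and Mattila \cite{Mat75} asserts that, for $\gamma_{d,k}$-almost every $V$,
\begin{equation}\label{eq:marstrand}
\hd\big(K\cap(z+V)\big)\ =\ s-(d-k)\qquad\text{for $\Hm^s$-almost every $z\in K$.}
\end{equation}
There are two kinds of exceptions in this statement. Exceptional directions were studied by Orponen \cite{Orp14}. Our concern is with the exceptional points in a typical direction. They form an $\Hm^s$-null set, but \eqref{eq:marstrand} does not bound its dimension. Mattila raised the problem of doing so in \cite[Section 6.4]{Mat15}.

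\subsection{Heavy and light slices}

A slice can violate \eqref{eq:marstrand} by being too large (\emph{heavy}) or too small (\emph{light}). D\k{a}browski \cite{Dab24} treated heavy slices of Ahlfors regular sets. For general planar sets, D\k{a}browski, Orponen and Wang \cite{DOW24} found the sharp bound $\min\{s,3-s\}$ for the part covered by heavy lines.

For light slices, the object to be estimated is the \emph{$u$-light part}
\[
L_u(K,V)\ =\ \big\{z\in K:\ \hd\big(K\cap(z+V)\big)\le u\big\}.
\]
This problem is close to the visibility problem. For $e\in S^{d-1}$, write $\ell^+(z,e)=\{z+re:r\ge0\}$. The \emph{visible part} of $K$ consists of the points $z$ for which $K\cap\ell^+(z,e)=\{z\}$. It was long conjectured to have dimension at most $d-1$ for almost every $e$. After partial results, including the bound $d-\frac16$ of \cite{Dab24}, Orponen and Rutar \cite{OR26} showed that the correct planar bound is $\frac32$. Their example, for which see also \cite{Orp26}, has the following stronger property.

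\begin{thm}[\cite{OR26}]\label{thm:OR}
There is a compact set $K\subset\R^2$ such that, for every slope in $[-1,1]$, the points $z\in K$ at which the line of that slope meets $K$ only in $z$ form a set of Hausdorff dimension at least $\frac32$.
\end{thm}

He, Jian and Liang \cite{HJL26} deduced from the planar bound that visible parts in $\R^d$ have dimension at most $d-\frac12$ in almost every direction.

Orponen and Rutar point out that Theorem \ref{thm:OR} gives the lower bound $\frac32$ in Mattila's problem on light lines. Their upper bound produces a second point of $K$ on a line, and gives no lower bound for the dimension of the slice. We are not aware of any earlier non-trivial upper bound for $\hd L_u(K,V)$ valid for all compact sets.

\section{Main results}

\subsection{The almost sure upper bound}

Our main theorem needs no hypothesis on $K$ other than compactness.

\begin{thm}\label{thm:main}
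Let $k\in\{1,2\}$, let $d>k$, and let $K\subset\R^d$ be compact. Then for $\gamma_{d,k}$-almost all $V\in G(d,k)$ and all $u\in[0,k]$,
\begin{equation}\label{eq:main}
\hd L_u(K,V)\ \le\ \max\Big\{d-\frac k2,\ d-k+u\Big\}.
\end{equation}
\end{thm}

The proof occupies Sections \ref{sec:tubes} and \ref{sec:main}. In particular, if $s>d-\frac k2$ and $u<s-(d-k)$, then the points at which the slice in \eqref{eq:marstrand} has dimension at most $u$ form a set of dimension strictly less than $s$. The theorem can also be read as a slicing theorem in which the base points may be chosen after the direction.

\begin{cor}\label{cor:strong}
Let $k$, $d$ and $K$ be as above. For $\gamma_{d,k}$-almost all $V$, every set $E\subset K$ with $\hd E>d-\frac k2$ satisfies
\[
\sup_{z\in E}\ \hd\big(K\cap(z+V)\big)\ \ge\ \hd E-(d-k).
\]
\end{cor}

Indeed, if $u$ is this supremum then $E\subset L_u(K,V)$, and \eqref{eq:main} applies.

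\subsection{Sharpness}

The bound is attained for every value of the parameters.

\begin{thm}\label{thm:sharp}
Let $k\in\{1,2\}$, $d>k$ and $u\in[0,k]$. There are a compact set $K\subset\R^d$ with $\hd K=d$ and a non-empty open set $U\subset G(d,k)$ such that
\[
\hd L_u(K,V)\ \ge\ \max\Big\{d-\frac k2,\ d-k+u\Big\}\qquad\text{for all }V\in U.
\]
\end{thm}

We prove this in Section \ref{sec:sharp}. For $k=1$ the term $d-\frac12$ comes from Theorem \ref{thm:OR}, while for $k=2$ we construct a new example. The two theorems settle the problem in $\R^2$ and $\R^3$, and for lines and planes in every dimension. They also exhibit a jump. In the plane, a $\frac32$-dimensional set of points can have singleton slices in every direction of an interval. On the other hand, in almost every direction, every subset of $K$ of dimension greater than $\frac32$ contains a point whose slice has dimension greater than $\frac12$.

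We do not settle the case $k\ge3$.

\begin{ques}
Is $d-k+\max\{1,u\}$ the sharp bound for every $k\ge2$?
\end{ques}

\subsection{Half-lines and visible parts}

When $k=1$, it is enough to look forwards along the line.

\begin{thm}\label{thm:rays}
Let $d\ge2$ and let $K\subset\R^d$ be compact. Then for almost all $e\in S^{d-1}$ and all $u\in[0,1]$,
\[
\hd\big\{z\in K:\ \hd\big(K\cap\ell^+(z,e)\big)\le u\big\}\ \le\ \max\Big\{d-\frac12,\ d-1+u\Big\}.
\]
\end{thm}

The proof is in Section \ref{sec:rays}. The case $u=0$ contains the almost sure bounds for visible parts in \cite{OR26,HJL26}, which we do not use. Taking $u=\frac12$, the same bound $d-\frac12$ holds for all points that are hidden behind a set of dimension at most $\frac12$.

\subsection{The tube-counting method}

Parts of our proof resemble the argument by which Falconer, Fraser and K\"aenm\"aki \cite[Section 4]{FFK26} bound the Assouad spectrum of typical projections. That argument has two steps. The Borel--Cantelli lemma provides one scale at which many directions carry a bad tube. The overlaps of these tubes are then controlled by a two-scale covering bound, which in their setting is supplied by the Assouad spectrum.

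A light slice need not have small Assouad spectrum. However, an optimal dyadic cover of it automatically obeys a two-scale bound of the same form, namely \eqref{eq:KT} below. This is the familiar non-concentration condition of Katz and Tao. We use it to control overlaps in Lemma \ref{lem:overlap}, and we select a scale by the Borel--Cantelli lemma in Proposition \ref{prop:positive}.

To pass between scales we use the high-low method of Guth, Solomon and Wang \cite{GSW19}. Combining it with an initial estimate to bound incidences from below goes back to Roth's work on the Heilbronn problem. This scheme was developed by Cohen, Pohoata and Zakharov \cite{CPZ25} and applied to visibility in \cite{OR26}. Lemma \ref{lem:overlap} is in the spirit of the incidence estimates of Fu and Ren \cite{FR24}. The main new step is Proposition \ref{prop:light}, which shows that light planes carry no incidences in the limit. We give all the incidence arguments in full.

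We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on fixed data but not on the scales. The half-open dyadic cubes of side $2^{-j}$, in any Euclidean space, are denoted by $\D_j$. Logarithms are to base $2$, and $a_+=\max\{a,0\}$.

\section{Tube counting with a two-scale covering bound}\label{sec:tubes}

Let $k\in\{1,2\}$, and put $n=d-k$ and $N=nk$. Points are written as $z=(x,y)\in\R^k\times\R^n$, always with $x\in[0,1)^k$. A \emph{plane} is a pair $\ell=(\theta,c)$, where $\theta\in[0,1)^N$ is an $n\times k$ matrix and $c\in\R^n$. We identify it with the graph $y=c+\theta x$. The plane of slope $\theta$ through $z$ is $\ell(z,\theta)=(\theta,y-\theta x)$. The letter $Q$ denotes dyadic cubes of points, and $T$ denotes dyadic cubes of planes, which play the role of tubes. All measures are finite and have bounded support.

There is a constant $R_0=R_0(d)$ with the following property. If $Q,T\in\D_j$ and some plane in $T$ meets $Q$, then $|y-c-\theta x|\le R_02^{-j}$ for all $(x,y)\in Q$ and $(\theta,c)\in T$. Fix a non-negative $\varphi\in C_c^\infty(\R^n)$ with integral $1$ which is positive on the closed ball $B(0,R_0)$. For a function $g$ on $\R^n$, write $g_j=2^{nj}g(2^j\,\cdot)$. Given a measure $\mu$ on points and a measure $\lambda$ on planes, define
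\begin{gather*}
\Inc_j(\mu,\lambda)\ =\ \iint\varphi_j(y-c-\theta x)\dd\mu(x,y)\dd\lambda(\theta,c),\\
\En_j(\mu)\ =\ 2^{dj}\sum_{Q\in\D_j}\mu(Q)^2,\qquad
\En_j(\lambda)\ =\ 2^{(N+n)j}\sum_{T\in\D_j}\lambda(T)^2.
\end{gather*}

\subsection{Changing scale}

We begin with the form of the high-low inequality that we need. Its constants depend only on $d$ and $\varphi$, and in particular not on the size of the supports.

\begin{lem}\label{lem:highlow}
We have $\Inc_0(\mu,\lambda)\lesssim(\En_0(\mu)\En_0(\lambda))^{1/2}$ and, for $j\ge0$,
\[
|\Inc_{j+1}(\mu,\lambda)-\Inc_j(\mu,\lambda)|\ \lesssim\ \big(2^{-kj}\En_j(\mu)\En_j(\lambda)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
In $\Inc_0$, each unit cube of points interacts with boundedly many unit cubes of planes, and conversely. The first claim thus follows from the Cauchy--Schwarz inequality.

Let $g\in C_c^\infty(\R^n)$ have integral zero, and let $m$ be a signed measure with $|m|\le\mu$. Put $F_{g,m}(\theta,c)=\int g_j(y-c-\theta x)\dd m(x,y)$. We claim that
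\begin{equation}\label{eq:L2}
\int_{[0,1)^N}\int_{\R^n}|F_{g,m}|^2\dd c\dd\theta\ \lesssim_g\ 2^{-kj}\En_j(\mu).
\end{equation}
By Plancherel's theorem in $c$, the left side equals
\[
\int_{\R^n}|\widehat g(-2^{-j}\xi)|^2\int_{[0,1)^N}|\widehat m(-\theta^{\mathsf T}\xi,\xi)|^2\dd\theta\dd\xi.
\]
The image of Lebesgue measure under $\theta\mapsto\theta^{\mathsf T}\xi\in\R^k$ has density $\lesssim|\xi|^{-k}$, and is supported in a ball about $0$ of radius $\lesssim|\xi|$. Since $\widehat g(0)=0$ and $k\le2$, we have $|\widehat g(\xi)|^2|\xi|^{-k}\lesssim(1+|\xi|^2)^{-d}$. Hence the left side of \eqref{eq:L2} is
\[
\lesssim\ 2^{-kj}\int_{\R^d}\frac{|\widehat m(\zeta)|^2}{(1+|2^{-j}\zeta|^2)^{d}}\dd\zeta
\ \lesssim\ 2^{-kj}2^{dj}\iint e^{-2^j|z-z'|}\dd\mu(z)\dd\mu(z')
\ \lesssim\ 2^{-kj}\En_j(\mu).
\]
Here we used that the Fourier transform of $(1+|\zeta|^2)^{-d}$ is $\lesssim e^{-|z|}$. The last step follows by splitting into cubes of $\D_j$ and using $2\mu(Q)\mu(Q')\le\mu(Q)^2+\mu(Q')^2$.

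Now let $F=F_{\psi,\mu}$ with $\psi=\varphi_1-\varphi$, so that $\Inc_{j+1}-\Inc_j=\int F\dd\lambda$. Each $2^{-j|\alpha|}\partial^\alpha F$ is of the form $\pm F_{g,m}$, where $g$ is a derivative of $\psi$ and $m$ is $\mu$ multiplied by a monomial in $x$. The Sobolev inequality on each cube $T$, together with \eqref{eq:L2}, gives
\[
\sum_{T\in\D_j}\sup_T|F|^2\ \lesssim\ 2^{(N+n)j}\sum_{|\alpha|\le N+n}2^{-2j|\alpha|}\iint|\partial^\alpha F|^2\ \lesssim\ 2^{(N+n)j}2^{-kj}\En_j(\mu).
\]
Apply the Cauchy--Schwarz inequality to $\sum_T\lambda(T)\sup_T|F|$.
\end{proof}

\subsection{Counting overlaps}

Fix $v>0$ and an integer $p\ge1$. Suppose that each plane $\ell$ is assigned, in a Borel way, a family $\G_p(\ell)\subset\D_p$ of cubes in $[0,1)^k$ such that
\begin{equation}\label{eq:KT}
\#\{I\in\G_p(\ell):I\subset J\}\ \le\ 2^{v(p-i)}\qquad\text{for all }0\le i\le p\text{ and }J\in\D_i.
\end{equation}
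For $I\in\D_p$, let $x_I$ be the lower corner of $I$. If $\nu$ is a measure on planes, let $\nu_I$ be its restriction to $\{\ell:I\in\G_p(\ell)\}$. The next lemma bounds how often two planes select the same cube $I$ and pass close to each other above it.

\begin{lem}\label{lem:overlap}
If \eqref{eq:KT} holds, then
\[
2^{np}\sum_{I\in\D_p}\ \sum_{B\in\D_p}\nu_I\big(\{(\theta,c):c+\theta x_I\in B\}\big)^2\ \lesssim\ p\sum_{i=0}^p2^{v(p-i)}\En_i(\nu).
\]
\end{lem}

\begin{proof}
Let $\eta$ be the sum over $I$ of the images of $\nu_I$ under $(\theta,c)\mapsto(x_I,c+\theta x_I)$. This is a measure on points. Put
\[
e_i\ =\ 2^{-ki}\En_i(\eta)\ =\ 2^{ni}\sum_{Q\in\D_i}\eta(Q)^2,
\]
so that the quantity to be estimated is $e_p$.

Let $0\le i\le p$ and $Q\in\D_i$. By \eqref{eq:KT}, one plane contributes at most $2^{v(p-i)}$ marked points to $Q$, so
\[
\eta(Q)\ \le\ 2^{v(p-i)}\nu(\{\ell:\ell\cap Q\ne\emptyset\}).
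\]
If $(\theta,c)$ meets $Q$, then $\varphi_i(y-c-\theta x)\gtrsim2^{ni}$ throughout $Q$. Multiplying by $2^{ni}\eta(Q)$, summing over $Q$, and using Lemma \ref{lem:highlow}, we obtain
\[
2^{-v(p-i)}e_i\ \lesssim\ \Inc_i(\eta,\nu)\ \lesssim\ \sum_{h=0}^{p}\big(e_h\En_h(\nu)\big)^{1/2}.
\]
The finite number $X=\max_{0\le i\le p}2^{-v(p-i)}e_i$ therefore satisfies
\[
X\ \lesssim\ X^{1/2}\sum_{h=0}^p\big(2^{v(p-h)}\En_h(\nu)\big)^{1/2}.
\]
Since $e_p\le X$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Light planes carry no incidences}

From now on we fix $t\le d$ with
\[
\kappa\ =\ t-n-\frac k2\ >\ 0,
\]
and consider measures satisfying
\begin{equation}\label{eq:marginals}
\mu(Q)\ \lesssim\ 2^{-tj},\qquad\lambda(T)\ \lesssim\ 2^{-(t+N-k)j}\qquad(Q,T\in\D_j,\ j\ge0).
\end{equation}
Both $\En_j(\mu)$ and $\En_j(\lambda)$ are then $\lesssim2^{(d-t)j}$, and so
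\begin{equation}\label{eq:crude}
\big(2^{-kj}\En_j(\mu)\En_j(\lambda)\big)^{1/2}\ \lesssim\ 2^{-\kappa j}.
\end{equation}
By Lemma \ref{lem:highlow}, the limit $\Inc_\infty(\mu,\lambda)=\lim_{j\to\infty}\Inc_j(\mu,\lambda)$ exists.

\begin{prop}\label{prop:light}
Let $0<v<t-n$, and let $\mu$ and $\lambda$ satisfy \eqref{eq:marginals}. Suppose that $\mu$ is supported on a compact set $K\subset(0,1)^k\times\R^n$, and that $\lambda$ is supported on a compact set $\mathcal L$ of planes with $\hd(K\cap\ell)<v$ for all $\ell\in\mathcal L$. Then $\Inc_\infty(\mu,\lambda)=0$.
\end{prop}

\begin{proof}
For $I\in\D_p$, let $\mu_I$ be the restriction of $\mu$ to $I\times\R^n$. Put $\gamma=\min\{\kappa,(t-n-v)/2\}>0$. We first show that, for any assignment $\G_p$ satisfying \eqref{eq:KT},
\begin{equation}\label{eq:onelevel}
\sum_{I\in\D_p}\Inc_j(\mu_I,\lambda_I)\ \lesssim\ p\,2^{-\gamma p}\qquad\text{for all }j\ge p.
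\end{equation}

Consider $j=p$. Each plane selects at most $2^{vp}$ cubes $I$, and above each of them it interacts with boundedly many cubes $Q\in\D_p$. So
\begin{equation}\label{eq:base}
\sum_I\Inc_p(\mu_I,\lambda_I)\ \lesssim\ 2^{vp}2^{np}2^{-tp}\ \le\ 2^{-\gamma p}.
\end{equation}

Next let $j=p+w$ with $w\ge0$, and write
\[
\Delta_j\ =\ \sum_I|\Inc_{j+1}(\mu_I,\lambda_I)-\Inc_j(\mu_I,\lambda_I)|.
\]
For a fixed $I$, use the changes of variables
\[
(x,y)\mapsto\big(2^p(x-x_I),\,2^py\big),\qquad(\theta,c)\mapsto\big(\theta,\,2^p(c+\theta x_I)\big).
\]
They multiply $y-c-\theta x$ by $2^p$. Thus $\Inc_j(\mu_I,\lambda_I)$ is $2^{np}$ times $\Inc_w$ of the image measures, and likewise for $j+1$. Apply Lemma \ref{lem:highlow} to the image measures, and sum over $I$ by the Cauchy--Schwarz inequality. Since $\sum_{Q\in\D_j}\mu(Q)^2\lesssim2^{-tj}$, we get
\begin{equation}\label{eq:Delta}
\Delta_j\ \lesssim\ 2^{np+(N+2n)w/2}\,2^{-tj/2}\,R_j^{1/2},
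\end{equation}
where
\[
R_j\ =\ \sum_{D\in\D_w}\ \sum_{I\in\D_p}\ \sum_{B\in\D_j}\lambda_I\big(\{(\theta,c):\theta\in D,\ c+\theta x_I\in B\}\big)^2.
\]

To estimate $R_j$, fix a cube of slopes $D\in\D_w$, with lower corner $\theta_D$. Let $\nu^D$ be the image of $\lambda|_{D\times\R^n}$ under
\[
(\theta,c)\mapsto(\tilde\theta,\tilde c)=\big(2^w(\theta-\theta_D),\,2^wc\big),
\]
and let each image plane keep the family $\G_p$ of its preimage. We have $\tilde c+\tilde\theta x_I=2^w(c+\theta x_I-\theta_Dx_I)$. For fixed $I$, the conditions $c+\theta x_I\in B$ therefore say that $\tilde c+\tilde\theta x_I$ lies in the cubes of a translated grid of side $2^{-p}$. Replacing this grid by $\D_p$ changes the sum of squares by a bounded factor. Moreover,
\[
\sum_D\En_i(\nu^D)\ =\ 2^{-(N+n)w}\En_{w+i}(\lambda).
\]
Lemma \ref{lem:overlap} now gives
\begin{align*}
R_j\ &\lesssim\ p\,2^{-np-(N+n)w}\sum_{i=0}^p2^{v(p-i)}2^{(d-t)(w+i)}\\
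&\lesssim\ p^2\,2^{-np-(N+n)w}\,2^{(d-t)j+(v+t-d)_+p}.
\end{align*}
Inserting this in \eqref{eq:Delta} yields
\[
\Delta_j\ \lesssim\ p\,2^{-\kappa j+(v+t-d)_+p/2}.
\]
As $\kappa-(v+t-d)/2=(t-n-v)/2$, we conclude that $\sum_{j\ge p}\Delta_j\lesssim p\,2^{-\gamma p}$. Together with \eqref{eq:base}, this proves \eqref{eq:onelevel}.

It remains to choose the families. Fix $p_0\ge1$ and $\ell\in\mathcal L$. The projection of $K\cap\ell$ to $\R^k$ is a compact $\Hm^v$-null subset of $(0,1)^k$. It therefore lies in the interior of a union $W$ of finitely many dyadic cubes $I\subset[0,1)^k$ with $\sum\side(I)^v\le2^{-vp_0}$. Among the covers of $W$ by these cubes and their dyadic ancestors in $[0,1)^k$, choose one, $\G(\ell)$, which minimises $\sum\side(I)^v$. Its cubes are disjoint and have side at most $2^{-p_0}$. Each family $\G_p(\ell)=\G(\ell)\cap\D_p$ satisfies \eqref{eq:KT}, since otherwise we could lower the sum by replacing the offending cubes by $J$.

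By compactness of $K$, the quantity $|y-c-\theta x|$ is bounded away from zero on the set of $(x,y)\in K$ with $x\notin\bigcup\G(\ell)$. This remains true, with the same family, for all planes $(\theta,c)$ near $\ell$. Since $\mathcal L$ is compact, we may arrange that $\ell\mapsto\G(\ell)$ is Borel and takes finitely many values, and that the lower bound is uniform on $\mathcal L$. As $\varphi$ has compact support, it follows that for all large $j$,
\[
\Inc_j(\mu,\lambda)\ =\ \sum_{p\ge p_0}\sum_{I\in\D_p}\Inc_j(\mu_I,\lambda_I),
\]
where only a fixed finite set of $p$ contributes. By \eqref{eq:onelevel}, $\Inc_\infty(\mu,\lambda)\lesssim\sum_{p\ge p_0}p\,2^{-\gamma p}$, with a constant independent of $p_0$. Let $p_0\to\infty$.
\end{proof}

\section{A scale with many incidences: proof of Theorem \ref{thm:main}}\label{sec:main}

Let $P$ be a Borel probability measure on pairs $\omega=(z,\theta)$ such that
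\begin{equation}\label{eq:Frostman}
P(Q\times D)\ \lesssim\ 2^{-(t+N)j}\qquad\text{for all }Q,D\in\D_j\text{ and }j\ge0.
\end{equation}
Let $\mu$ and $\lambda$ be its images under $\omega\mapsto z$ and $\omega\mapsto\ell(\omega)$. For a Borel set $E$, let $\mu_E$ and $\lambda_E$ be the corresponding images of $P|_E$. All these measures satisfy \eqref{eq:marginals}. Indeed, there are $2^{Nj}$ cubes of slopes, and the planes in a cube $T\in\D_j$ meet $\lesssim2^{kj}$ cubes $Q\in\D_j$.

\subsection{Incidences that survive in the limit}

\begin{prop}\label{prop:positive}
If $P$ satisfies \eqref{eq:Frostman} with $t>n+\frac k2$, then $\Inc_\infty(\mu_E,\lambda_E)>0$ for some Borel set $E$.
\end{prop}

\begin{proof}
Put $C_1=N+2n+1$. Fix $\eps\in(0,1)$ with $(C_1+3)\eps<\kappa$, and an integer $M\ge1$ with $\kappa M\ge\frac k2+1$. Let $Q_j(\omega)$ and $T_j(\omega)$ be the cubes of $\D_j$ containing $z$ and $\ell(\omega)$, and define
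\[
a_j=-\log\mu(Q_j(\omega)),\qquad b_j=-\log\lambda(T_j(\omega)),\qquad S_j=a_j+b_j-(N+2n)j.
\]
These are finite almost surely, and $a_j$ and $b_j$ are non-decreasing in $j$. By \eqref{eq:marginals}, $S_j\ge2\kappa j-O(1)$. Hence almost every $\omega$ has infinitely many indices $p$ for which
\begin{equation}\label{eq:future}
S_j(\omega)\ \ge\ S_p(\omega)\qquad\text{for all }j\ge p.
\end{equation}
Counting cubes shows that each of the inequalities
\begin{equation}\label{eq:upper}
a_j(\omega)\ \le\ (d+\eps)j,\qquad b_j(\omega)\ \le\ (N+n+\eps)j
\end{equation}
fails with probability $\lesssim2^{-\eps j}$. So almost surely both hold for all large $j$.

Let $A_p$ be the set where \eqref{eq:future} holds and \eqref{eq:upper} holds for all $j\ge p$. Almost every $\omega$ lies in infinitely many $A_p$. By the Borel--Cantelli lemma, $P(A_p)\ge p^{-2}$ for infinitely many $p$. Fix a large such $p$.

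Call $q$ a \emph{grid scale} if $q=p+i\lceil\eps p\rceil\le Mp$ for some integer $i\ge0$. The number of grid scales is bounded independently of $p$, and on $A_p$ the corresponding $a_q$ and $b_q$ lie in $[0,O(p)]$. By the pigeonhole principle, there is a Borel set $E\subset A_p$ with
\[
P(E)\ \gtrsim\ p^{-2}
\]
on which each of these functions oscillates by at most $\eps p$. Put
\[
\alpha=\inf_Ea_p,\qquad\beta=\inf_Eb_p,\qquad\sigma=\alpha+\beta-(N+2n)p.
\]
By \eqref{eq:upper},
\begin{equation}\label{eq:sigma}
\sigma\ \le\ (k+2\eps)p.
\end{equation}

We first bound the contribution of the scales finer than $2^{-p}$. Let $p\le j\le Mp$, and let $q$ be the largest grid scale with $q\le j$, so that $j-q\le\eps p$. For $\omega,\omega'\in E$, monotonicity and \eqref{eq:future} give
\[
a_j(\omega)+b_j(\omega')\ \ge\ a_q(\omega)+b_q(\omega)-\eps p\ \ge\ \sigma+(N+2n)j-C_1\eps p.
\]
We have $\sum_{Q\in\D_j}\mu_E(Q)^2\le\sup_E2^{-a_j}$, and similarly for $\lambda_E$. Therefore
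\[
2^{-kj}\En_j(\mu_E)\En_j(\lambda_E)\ \le\ 2^{-\sigma+C_1\eps p}.
\]
For $j>Mp$ we use \eqref{eq:crude}, noting that $2^{-\kappa Mp}\le2^{-\sigma/2}$ by \eqref{eq:sigma}. Altogether,
\begin{equation}\label{eq:error}
\sum_{j\ge p}\big(2^{-kj}\En_j(\mu_E)\En_j(\lambda_E)\big)^{1/2}\ \lesssim\ p\,2^{-\sigma/2+C_1\eps p}.
\end{equation}

We now count incidences at scale $2^{-p}$. There are at most $2^{\alpha+\eps p}$ cubes of the form $Q_p(\omega)$ with $\omega\in E$, and at most $2^{\beta+\eps p}$ cubes of the form $T_p(\omega)$. Call $\omega\in E$ \emph{good} if
\[
\mu_E(Q_p(\omega))\ \ge\ \tfrac14P(E)2^{-\alpha-\eps p}.
\]
The good $\omega$ have total mass at least $\frac34P(E)$. Let $g(T)$ be the mass of the good $\omega$ with $T_p(\omega)=T$, and call $T$ \emph{rich} if
\[
g(T)\ \ge\ \tfrac14P(E)2^{-\beta-\eps p}.
\]
Then $\sum_{T\text{ rich}}g(T)\ge\frac12P(E)$.

By \eqref{eq:Frostman}, the good $\omega$ with $T_p(\omega)=T$ occupy $\gtrsim g(T)2^{(t+N)p}$ different cubes $Q\in\D_p$. Each of these cubes meets a plane in $T$, so $\varphi_p(y-c-\theta x)\gtrsim2^{np}$ on $Q\times T$. Since $\lambda_E(T)\ge g(T)$,
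\begin{equation}\label{eq:initial}
\begin{split}
\Inc_p(\mu_E,\lambda_E)\ &\gtrsim\ 2^{np}\sum_{T\text{ rich}}g(T)\cdot g(T)2^{(t+N)p}\cdot P(E)2^{-\alpha-\eps p}\\
&\gtrsim\ p^{-6}\,2^{(t-n)p-\sigma-2\eps p}.
\end{split}
\end{equation}
By \eqref{eq:sigma}, the ratio of the last expression to the right side of \eqref{eq:error} is at least
\begin{equation}\label{eq:ratio}
p^{-7}\,2^{(\kappa-(C_1+3)\eps)p},
\end{equation}
which tends to infinity with $p$. If $p$ is large enough, Lemma \ref{lem:highlow} therefore gives $\Inc_\infty(\mu_E,\lambda_E)\ge\frac12\Inc_p(\mu_E,\lambda_E)>0$.
\end{proof}

\subsection{Completing the proof}\label{sec:complete}

Suppose that Theorem \ref{thm:main} fails. The sets $L_u(K,V)$ increase with $u$. So there are rational numbers $u\ge0$ and
\[
t\ >\ \max\Big\{n+\frac k2,\ n+u\Big\}
\]
such that $\hd L_u(K,V)>t$ for a set of $V$ of positive outer measure. After a rotation, we may assume that these $V$ are the graphs of matrices $\theta\in(0,1)^N$. In this chart, $\gamma_{d,k}$ is equivalent to Lebesgue measure. After a homothety and a translation, we may also assume that $K\subset(0,1)^d$. Let
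\[
L\ =\ \big\{(z,\theta)\in K\times(0,1)^N:\ \hd\big(K\cap\ell(z,\theta)\big)\le u\big\},
\]
and denote its sections by $L_\theta\subset K$. An open cover of one slice of $K$ also covers all nearby slices. Hence the Hausdorff content $\Hm^s_\infty(K\cap\ell(z,\theta))$ is upper semicontinuous in $(z,\theta)$ for each $s>0$, and $L$ is Borel.

For an integer $C$, consider the pairs $(\theta,m)$ such that $m$ is a probability measure on $K$, $m(L_\theta)=1$, and $m(Q)\le C\side(Q)^t$ for every dyadic cube $Q$. They form a Borel set; see \cite[Theorem 17.25]{Kec95}. Its projection to the $\theta$ variable is analytic, and hence Lebesgue measurable. By Frostman's lemma for Borel sets \cite[Theorem 8.8]{Mat95}, this projection $\Theta$ has positive measure for some $C$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95} provides a Lebesgue measurable selection $\theta\mapsto m_\theta$ on $\Theta$.

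The measure $\int_\Theta m_\theta\times\delta_\theta\dd\theta$ is non-zero, is carried by $L$, and satisfies \eqref{eq:Frostman}. Restrict it to a compact set $L_0\subset L$ of positive measure, and normalise it to obtain $P$.

Proposition \ref{prop:positive} gives a set $E$ with $\Inc_\infty(\mu_E,\lambda_E)>0$. However, $\mu_E$ is supported on $K$, and $\lambda_E$ is supported on the compact set $\{\ell(\omega):\omega\in L_0\}$. Every plane in this set meets $K$ in dimension at most $u$. Proposition \ref{prop:light}, with any $v\in(u,t-n)$, gives $\Inc_\infty(\mu_E,\lambda_E)=0$. This contradiction proves Theorem \ref{thm:main}.

\section{Light half-lines: proof of Theorem \ref{thm:rays}}\label{sec:rays}

Here $k=1$. Suppose that the theorem fails. The argument of Section \ref{sec:complete} applies equally to half-lines. It gives $t>\max\{n+\frac12,n+u\}$ and a probability measure $P$ satisfying \eqref{eq:Frostman}, supported on a compact set $L_0\subset K\times(0,1)^N$. For each $\omega=((x,y),\theta)\in L_0$, the part of $K\cap\ell(\omega)$ with first coordinate at least $x$ has dimension at most $u$.

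Choose $p$ and $E$ as in the proof of Proposition \ref{prop:positive}. Let $J\subset[0,1)$ be a dyadic interval, with left half $J^-$ and right half $J^+$. Let $\mu^J$ be the image under $\omega\mapsto z$ of the restriction of $P$ to $E\cap\{x\in J^+\}$. Let $\lambda^J$ be the image under $\omega\mapsto\ell(\omega)$ of its restriction to $E\cap\{x\in J^-\}$. Proposition \ref{prop:light} applies to the compact sets
\[
K\cap\{x\in\overline{J^+}\}\qquad\text{and}\qquad\{\ell(\omega):\omega\in L_0,\ x\in\overline{J^-}\},
\]
and shows that $\Inc_\infty(\mu^J,\lambda^J)=0$ for every $J$.

For fixed $i$, we have $\sum_{J\in\D_i}\En_j(\mu^J)\le\En_j(\mu_E)$ and $\sum_{J\in\D_i}\En_j(\lambda^J)\le\En_j(\lambda_E)$. Lemma \ref{lem:highlow}, the Cauchy--Schwarz inequality and \eqref{eq:error} therefore give
\begin{equation}\label{eq:rayupper}
\sum_{i=0}^{p-1}\sum_{J\in\D_i}\Inc_p(\mu^J,\lambda^J)\ \lesssim\ p^2\,2^{-\sigma/2+C_1\eps p}.
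\end{equation}
The left side is exactly the part of the double integral $\Inc_p(\mu_E,\lambda_E)$ in which the base point of the line lies in an earlier interval of $\D_p$ than the point being tested. Indeed, each such pair is separated by the midpoint of exactly one interval $J$ containing both.

We claim that this part still satisfies the lower bound \eqref{eq:initial}. Let $T$ be rich. The good $\omega$ whose $x$-coordinate lies in a given interval of $\D_p$ contribute $\lesssim2^{-(t+N)p}$ to $g(T)$, while
\[
g(T)\ \gtrsim\ p^{-2}2^{-(N+n+2\eps)p}
\]
by \eqref{eq:upper}. Since $t>n+2\eps$, each interval contributes at most $g(T)/3$ when $p$ is large. So there is a point $x_T\in2^{-p}\mathbb Z$ such that the good $\omega$ with $T_p(\omega)=T$ have mass at least $g(T)/3$ on each side of $x_T$. In \eqref{eq:initial}, use only the lines based to the left of $x_T$ and the cubes $Q$ to the right of $x_T$. This loses only a constant factor, and proves the claim.

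Comparing with \eqref{eq:rayupper}, we find that the quantity \eqref{eq:ratio} is $\lesssim p$. This is false for large $p$, and Theorem \ref{thm:rays} follows.

\section{Sets with large light parts: proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{Reduction to one example}

We consider slopes $\theta\in(0,1)^N$. Given an example $K$, we may add to it a unit ball so far away in the $y$ direction that no plane of such a slope meets both. Thus the requirement $\hd K=d$ can be ignored.

Let $C\subset\R^k$ be compact with $\hd C=u$. Every slice of $C\times[0,1]^n$ is bi-Lipschitz equivalent to a subset of $C$. So this whole set, which has dimension $d-k+u$, is $u$-light.

For the term $d-\frac k2$, it is enough to treat $d=k+1$. Indeed, suppose that a plane in $\R^{k+1}$ meets $K$ in a single point, and consider a plane in $\R^d$ lying above it. The latter meets $K\times[0,1]^{d-k-1}$ in at most one point, and taking this product raises dimensions by $d-k-1$. This observation is attributed to Keleti in \cite{OR26}. The case $k=1$ now follows from Theorem \ref{thm:OR}, and the case $k=2$ from the next result.

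\begin{prop}\label{prop:example}
There is a compact set $K\subset\R^3$ such that, for every $\theta\in[0,1]^2$, the set
$\{z\in K:K\cap\ell(z,\theta)=\{z\}\}$
has positive $\Hm^2$ measure.
\end{prop}

\subsection{Construction of the set}

We start from a known obstruction to interior points in projections; see \cite[Section 3]{Mat17}. Remove from $(0,1)^2$ all rational translates of a null set containing a line in every direction. Let $A$ be a compact subset of the remainder with positive area. Every orthogonal projection of $A$ onto a line is nowhere dense. Put
\[
A'\ =\ \{(x_1,\tfrac12,y):(x_1,y)\in A\}\subset(0,1)^3,\qquad\pi_\theta(x,y)=y-\theta\cdot x.
\]
If $F$ is a finite union of homothetic copies of $A'$, then $\pi_\theta(F)$ is compact and nowhere dense for every $\theta$.

List as $(U_i,U_i')_{i\ge0}$ all ordered pairs of open balls with rational centres and radii and disjoint closures. Let $c_0>0$ be a small constant. We construct integers $m_i$ and measures $\nu_{i,\theta}$ of mass $c_0$ on $[0,1)^3$, for $\theta\in[0,1]^2$, with these properties:
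\begin{enumerate}
\item $\nu_{i,\theta}$ is a multiple of Lebesgue measure on each $Q\in\D_{m_i}$, and $\nu_{i,\theta}(Q)\le c_0\side(Q)^2$ for these cubes;
\item $\nu_{i,\theta}(Q)\le\side(Q)^2$ for every dyadic cube $Q$.
\end{enumerate}
Start with $m_0=0$ and $c_0$ times Lebesgue measure.

Suppose that stage $i$ is complete. Increasing $m_i$ preserves (1), so we may assume that no cube of $\D_{m_i}$ has closure meeting both $U_i$ and $U_i'$. Call a cube of $\D_{m_i}$ in $[0,1)^3$ a \emph{source} if its closure meets $U_i$, and an \emph{obstacle} if its closure meets $U_i'$. Let $F$ be the union of the homothetic images of $A'$ in the obstacles.

For each source $Q$, with centre $z_Q$, and each $\theta$, choose a number $c_{Q,\theta}$ within $\side(Q)/10$ of $\pi_\theta(z_Q)$ whose distance from $\pi_\theta(F)$ is as large as possible. If there are no obstacles, take $c_{Q,\theta}=\pi_\theta(z_Q)$. This distance is positive, and its maximal value depends continuously on $\theta$. It is therefore at least some $\rho>0$ which is independent of $Q$ and $\theta$.

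Now redistribute $\nu_{i,\theta}$, keeping the mass of each $Q\in\D_{m_i}$ fixed. In an obstacle, spread the mass uniformly over the copy of $A'$. In a source, spread it uniformly over the intersection of $Q$ with the plane $\{\pi_\theta=c_{Q,\theta}\}$. Leave the other cubes unchanged. The sets used have area $\gtrsim\side(Q)^2$. So the new measure of each dyadic cube $Q'\subset Q$ is
\[
\lesssim\ \nu_{i,\theta}(Q)\frac{\side(Q')^2}{\side(Q)^2}\ \le\ c_0\side(Q')^2,
\]
where the implied constant depends only on $A$. Thus (2) persists, provided that $c_0$ was chosen small enough.

Choose $m'>m_i$ with $6\cdot2^{-m'}<\rho$. On each cube of $\D_{m'}$, replace the new measure by the multiple of Lebesgue measure with the same mass, and call the result $\nu_{i+1,\theta}$. It satisfies (2). Each further dyadic subdivision divides masses by $8$ and squared side lengths by $4$. So it also satisfies (1) with $m_{i+1}=m'+\lceil\log(1/c_0)\rceil$.

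Let $E_{i,\theta}$ be the support of $\nu_{i,\theta}$, and let $K_i=\bigcup_\theta E_{i,\theta}$. These sets are finite unions of closed dyadic cubes, and they decrease with $i$. Define
\[
E_\theta\ =\ \bigcap_iE_{i,\theta},\qquad K\ =\ \bigcap_iK_i.
\]

\subsection{The slices of the set}

Any weak limit point of $(\nu_{i,\theta})_i$ has mass $c_0$ and is supported on $E_\theta\subset K$. By (2), it gives mass $\lesssim r^2$ to balls of radius $r$. Hence $\Hm^2(E_\theta)>0$.

Let $z\in E_\theta$ and $z'\in K\setminus\{z\}$, and choose $i$ with $z\in U_i$ and $z'\in U_i'$. We use the notation of the step from $i$ to $i+1$. Since $z\in E_{i+1,\theta}$, it lies in the closure of a cube of $\D_{m'}$ which is contained in a source $Q$ and meets the plane $\{\pi_\theta=c_{Q,\theta}\}$. Since $z'\in K_{i+1}$, it lies in the closure of a cube of $\D_{m'}$ which is contained in an obstacle and meets $F$. The function $\pi_\theta$ oscillates by at most $3\cdot2^{-m'}$ on each of these cubes. Consequently
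\[
|\pi_\theta(z)-\pi_\theta(z')|\ \ge\ \rho-6\cdot2^{-m'}\ >\ 0.
\]
Thus $K\cap\ell(z,\theta)=\{z\}$ for every $z\in E_\theta$. This proves Proposition \ref{prop:example}, and with it Theorem \ref{thm:sharp}.

\end{document}
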